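\documentclass[11pt, reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{natbib}
\bibpunct[ ]{(}{)}{,}{a}{}{,}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\epsilon}

\title{Coalescing KPZ fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

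\begin{document}
\maketitle

\begin{abstract}
Give every site and every height its own Poisson clocks, and use them to run ASEP from all initial conditions at once. Dauvergne and Zhang asked for the scaling limit of this coupling. We prove that the limit exists and does not depend on the asymmetry. It is a flow of KPZ fixed points that coalesce, and it is not the directed landscape. The proof measures one solution against another by a differential distance, and uses ordered solutions as coordinates for arbitrary ones.
\end{abstract}

\section{Introduction}

The KPZ fixed point of \cite{MQR} is the Markov process that describes one-dimensional random growth at large scales. It can be run from all initial conditions at once by the formula
$$ f\cL_{s,t}(y)=\sup_x\,\{f(x)+\cL(x,s;y,t)\},$$
where $\cL$ is the directed landscape of \cite{DOV}. In this coupling, adding a constant to $f$ adds the same constant to the solution. \cite{DZ} proved that no other monotone coupling with independent increments has this property.

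Discrete models can be coupled in many ways. For ASEP, the basic coupling converges to the landscape by \cite{ACH1,ACH2}. \cite{DZ} reach the same limit for a family of couplings in which the clocks are repeated along one direction in the lattice of sites and heights. In all these cases the limiting noise depends on space and time only; see \cite{GGH} for the landscape as a two-dimensional noise.

What happens when no clock is repeated? \citet[Problem 1.8]{DZ} ask for the scaling limit of this model, which they expect to be driven by a three-dimensional noise. With points in place of interfaces, the answer is the coalescing flow of \cite{Arratia}, or the Brownian web of \cite{FINR}: two paths are independent until they meet and equal afterwards. Two interfaces, however, can agree on part of the line and stay apart elsewhere, and they can cross.

We solve this problem for every value of the asymmetry. We know of no earlier result on the joint limit, even for two copies of TASEP.

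The method has parallels in \cite{RV}, who reconstruct the landscape from its geodesic trees. They subtract the landscape from a reference solution to get a \emph{differential distance}. They use two trees as \emph{coordinates}, between which a geodesic switches finitely often. They also use that the difference of two Busemann functions is a running maximum, a fact we borrow. Here a differential distance gives the gap between two ordered solutions, ordered solutions serve as coordinates, and the running maximum controls the points where a solution switches coordinate. The final exchange of time slabs, and the use of stationary data to estimate its error, follow \cite{DZ}.

\section{Main result}

\subsection{The free coupling}

A height function is a map $h:\Z\to\Z$ with steps $\pm1$ and $x+h(x)$ even. Fix $p\ge0$. In ASEP a local maximum drops by $2$ at rate $p+1$, and a local minimum rises by $2$ at rate $p$. These moves are driven by pairs of Poisson clocks.

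In the \textbf{basic coupling} each site $x$ has one pair of clocks, used by all height functions. In the \textbf{free coupling} each $(x,a)$ has its own independent pair, used by the height functions with $h(x)=a$. Both couplings are monotone, and the basic one commutes with adding even constants. When $p=0$, a ring at $x$ replaces $h(x)$ by $\max(h(x-1),h(x+1))-1$, and both couplings preserve pointwise maxima. As usual, comparisons between finitely many solutions can be checked one ring at a time.

We rescale a solution to
$$ h^\e(y,t)=\e^{1/2}h(2\e^{-1}y,\,2\e^{-3/2}t)+\e^{-1}t,$$
interpolated linearly in $y$. A \textbf{wedge} is the smallest height function through a given lattice point, called its tip. Rescaled height functions $f^\e$ are \textbf{admissible} with limit $f$ in either of two cases.
\begin{itemize}
\item $f^\e\le C(1+|x|)$, and $f^\e$ converges to a continuous $f$ uniformly on compacts.
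\item $f^\e$ is the maximum of a fixed number of wedges whose tips converge to points $(x_i,a_i)$, and $f(x)=\max\{a_i:x_i=x\}$, with $\max\emptyset=-\infty$.
\end{itemize}
Let $\cK^\e_{s,t}f^\e$ be the solution at time $t$, in the free coupling, started from $f^\e$ at time $s$. Brownian motions are two-sided and have variance $2$.

\begin{theorem}\label{thm:main}
Fix $p\ge0$. For $i=1,\dots,k$ let $s_i<t_i$, and let $f_i^\e$ be admissible with limit $f_i$. As $\e\to0$, the functions $\cK^\e_{s_i,t_i}f_i^\e$ converge jointly in law, uniformly on compacts. The law of the limit $(\cK_{s_i,t_i}f_i)_{i\le k}$ depends neither on $p$ nor on the approximations. Moreover:
\begin{enumerate}
\item $\cK_{s,t}f$ has the law of $f\cL_{s,t}$, and the operators of disjoint time intervals are independent. Almost surely, $\cK_{r,t}\cK_{s,r}f=\cK_{s,t}f$ and $\cK_{s,t}(f\vee g)=\cK_{s,t}f\vee\cK_{s,t}g$.
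\item The law of $\cK$ is invariant under translations of height, space and time, and under $1:2:3$ scaling.
\item Let $B$ be an independent Brownian motion, and fix $y$ and $t>0$. For every $c>0$, we have $\cK_{0,t}(B+c)(y)=\cK_{0,t}B(y)$ with positive probability. As $c\to\infty$, the pair $(\cK_{0,t}B(y),\,\cK_{0,t}(B+c)(y)-c)$ converges in law to $(B\cL_{0,t}(y),B\cL'_{0,t}(y))$, where $\cL,\cL'$ are independent landscapes.
\end{enumerate}
\end{theorem}

\begin{remark}
Part 3 shows that solutions coalesce and that distant heights see independent noise. Proposition \ref{prop:ordered} describes ordered solutions explicitly in terms of independent landscapes. We do not prove that $\cK$ generates a three-dimensional noise in the formal sense of Tsirelson.
\end{remark}

\subsection{Known results}

In the basic coupling, start a wedge at position $x$ and time $s$. Let $d^\e(x,s;y,t)$ be its rescaled height at $(y,t)$ minus the height of its tip.

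\begin{theorem}[\cite{ACH1,ACH2}]\label{thm:ACH}
In the basic coupling, $d^\e(\cdot,s;\cdot,t)$ converges to $\cL(\cdot,s;\cdot,t)$, and the solution from admissible data with limit $f$ converges to $f\cL_{s,t}$. The convergence is in law, uniform on compacts, and joint over countably many times and initial conditions.
\end{theorem}

For $\lambda\in\R$, let $S^\e_\lambda$ be the rescaled stationary solution, started from a random walk with mean slope $\lambda$. Given $T$, put
$$\|u\|=\sup_{y\in\R,\;0\le t\le T}\frac{|u(y,t)|}{(1+|y|)^{3/4}}.$$

\begin{lemma}\label{lem:tight}
As $\e\to0$, the functions $S^\e_\lambda(y,t)-\lambda y$ are tight for $\|\cdot\|$, with continuous limits.
\end{lemma}

\begin{proof}
Consider stationary ASEP with density in a compact subset of $(0,1)$. The centred height increment along a characteristic over a time $t\ge1$ has $L^q$ norm at most $C_qt^{1/3}$ for every $q$. This follows from the tail bounds of \cite{LS}; for $p=0$ see also \cite{EGO}. Spatial increments are those of a random walk. Kolmogorov's criterion gives tightness on compacts, and bounds all moments of the oscillation over a unit box. Stationarity in $y$ and a union bound over boxes give tightness for $\|\cdot\|$.
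\end{proof}

\begin{lemma}\label{lem:facts}
The following hold.
\begin{description}
\item[(i)] For $0\le s<t\le T$ and all $x,y$,
$$\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le \Xi\,(t-s)^{1/3}\log^2\frac{2(|x|+|y|+T+2)}{t-s},$$
where $\P(\Xi>a)\le Ce^{-ca^{3/2}}$.
\item[(ii)] The process $\cL(x,0;0,1)+x^2$ is stationary. On a compact interval, the increments of $\cL(\cdot,0;0,1)$ have a density with respect to Brownian motion, and this density has all moments.
\item[(iii)] Let $\beta_0,\beta_1,\dots$ be independent Brownian motions and $0<m<1$. The probability that $\beta_2\le\beta_1+m$ and $\beta_1\le\beta_0+m$ on $[0,1]$ is at most $Cm^3$.
\item[(iv)] The probability that $\max(\beta_1,\dots,\beta_n)\le\beta_0+m$ on $[0,1]$ is at most $C_nm^{\alpha_n}$, where $\alpha_n\to\infty$.
\end{description}
\end{lemma}

\begin{proof}
Part (i) is \citet[Corollary 10.7]{DOV}. The density bound in (ii) is from \cite{CHH}. Part (iii) is the non-collision estimate of \cite{Grabiner}, and (iv) is due to \cite{Kesten}.
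\end{proof}

\section{Limit flows}

We will repeatedly use the following observation:
\begin{equation}\label{eq:squeeze}
\text{if } X\le Y \text{ and } X\overset d=Y, \text{ then } X=Y \text{ almost surely.}
\end{equation}
We take all times, and the positions of all limiting tips, to be rational. This loses nothing, since $\Q$ may be replaced throughout by any countable subfield of $\R$.

Let $\cU$ be the set of functions $f:\Q\to[-\infty,\infty)$, not identically $-\infty$, with $f\le C(1+|x|)$ for some $C$. Continuous functions are identified with their restrictions to $\Q$. Let $\mathrm{NW}\subset\cU$ consist of the functions that are rational at finitely many points and $-\infty$ elsewhere. For $g\in\mathrm{NW}$, write $g\prec f$ if $g<f$ wherever $g$ is finite. Let $g^\e$ be the maximum of wedges obtained by rounding the tips of $g$ down to the lattice.

A single solution has the same law in both couplings. So by Theorem \ref{thm:ACH} the countable family $\cK^\e_{s,t}g^\e$, $g\in\m{NW}$, is tight. Take a subsequential limit $\cK_{s,t}g$, and set
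$$\cK_{s,t}f=\sup\{\cK_{s,t}g: g\in\mathrm{NW},\ g\prec f\},\qquad f\in\cU.$$
We call $\cK$ a \textbf{limit flow}. It is monotone in $f$ and has independent increments. Our task is to show that all limit flows, for all $p$, have the same law.

\begin{lemma}\label{lem:flow}
Let $\cK$ be a limit flow and $f\in\cU$.
\begin{description}
\item[(i)] $\cK_{s,t}f\overset d=f\cL_{s,t}$, and $\cK_{r,t}\cK_{s,r}f=\cK_{s,t}f$ almost surely.
\item[(ii)] If $f^\e$ is admissible with limit $f$, then $\cK^\e_{s,t}f^\e\to\cK_{s,t}f$ jointly with the convergence defining $\cK$.
\item[(iii)] If $\liminf f_n\ge f$ on $\Q$ and $f_n\cL_{s,t}\to f\cL_{s,t}$ uniformly on compacts almost surely, then $\cK_{s,t}f_n\to\cK_{s,t}f$ in probability.
\item[(iv)] If $p=0$, then $\cK_{s,t}(f\vee g)=\cK_{s,t}f\vee\cK_{s,t}g$ for all $g\in\cU$.
\end{description}
\end{lemma}

\begin{proof}
Choose an increasing sequence $g_n\prec f$ that eventually dominates every $g\prec f$. The functions $\cK_{s,t}g_n$ increase and converge in law to $f\cL_{s,t}$. This gives the first claim of (i). By \eqref{eq:squeeze}, the two definitions of $\cK$ agree on $\mathrm{NW}$.

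If $g\prec\cK_{s,r}f$, then $g\prec\cK_{s,r}g_n$ for some $n$, and monotonicity of ASEP gives $\cK_{r,t}g\le\cK_{s,t}f$. So $\cK_{r,t}\cK_{s,r}f\le\cK_{s,t}f$. Both sides have the same law, and \eqref{eq:squeeze} finishes (i).

For (ii), let $g\prec f$. The data $f^\e\vee g^\e$ are also admissible with limit $f$. By \eqref{eq:squeeze}, their solution has the same joint limits as that of $f^\e$. So any joint limit of $\cK^\e_{s,t}f^\e$ dominates $\cK_{s,t}g$, hence $\cK_{s,t}f$, and \eqref{eq:squeeze} applies again. Likewise in (iii), any joint limit of $\cK_{s,t}f_n$ dominates $\cK_{s,t}f$ and has the same law. Part (iv) holds before the limit for wedges, and passes to suprema.
\end{proof}

\section{The differential distance}

This section finds the joint law of ordered solutions. Fix a rational $T>0$, and call the multiples of $T2^{-n}$ in $[0,T]$ dyadic. Let $H$ be a continuous function on $\R\times[0,T]$ and let $\cL'$ be a landscape. In analogy with \cite{RV}, the \textbf{differential distance} between space-time points is
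$$\cD(q;q')=H(q')-H(q)-\cL'(q;q').$$
Our landscape will be independent of $H$, so $\cD$ takes both signs.

\begin{definition}
Let $f>H(\cdot,0)$ be continuous. An $n$-chain to $q$ is a sequence $q_j=(x_j,jT2^{-n})$, $0\le j\le J$, with $q_J=q$. Its \textbf{budgets} are
$$b_j=f(x_0)-H(q_0)-\sum_{i=1}^j\cD(q_{i-1};q_i).$$
Let $\Gamma_{n,\delta}(q)$ be the supremum of $b_J$ over the $n$-chains whose budgets are all at least $\delta$, or $0$ if there are none. For $q$ at a dyadic time, put
$$\Gamma[H,f,\cL'](q)=\sup_{\delta>0}\,\inf_n\,\Gamma_{n,\delta}(q),$$
where the infimum is over those $n$ for which the time of $q$ is a multiple of $T2^{-n}$.
\end{definition}

Thus a path spends its initial gap as it moves, and is discarded when the gap runs out.

\begin{proposition}\label{prop:ordered}
Let $\phi_1<\dots<\phi_k$ be piecewise linear, with compactly supported derivatives. Let $B$ be a Brownian motion and $\cL^1,\dots,\cL^k$ landscapes, all independent. At dyadic times define
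$$h_1(\cdot,t)=(\phi_1+B)\cL^1_{0,t},\qquad h_l=h_{l-1}+\Gamma[h_{l-1},\phi_l+B,\cL^l].$$
For every limit flow $\cK$ independent of $B$, the family $\cK_{0,t}(\phi_l+B)$ has the law of the family $h_l(\cdot,t)$, jointly with $B$.
\end{proposition}

\begin{proof}
\emph{The coupling.} Let $f_l^\e$ be a walk started near $\phi_l(0)$ that steps up with probability $\frac12+\frac14\e^{1/2}\phi_l'$. Use the same uniform variables for all $l$. These walks converge jointly to $\phi_l+B$, and are ordered with probability tending to $1$. The increments of each have a density, bounded in $L^2$, with respect to the symmetric walk. So Lemma \ref{lem:tight} applies to the solution $h^\e_l$ from $f_l^\e$.

Take independent systems $\Pi^1,\dots,\Pi^k$ of basic clocks. At site $x$, let $h_l^\e$ use $\Pi^j$, where $j$ is the least index with $h^\e_j(x)=h_l^\e(x)$. This has the law of the free coupling. The curves below $h_l^\e$ do not use $\Pi^l$.

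Fix $l\ge2$, and write $H^\e=h^\e_{l-1}$, $h^\e=h^\e_l$ and $f=\phi_l+B$. Let $d^\e$ and $S^\e_\lambda$, $\lambda\in\Z$, be driven by $\Pi^l$. Along a further subsequence we may assume that, almost surely, $H^\e\to H$, $h^\e\to h$ and $S^\e_\lambda-\lambda y\to S_\lambda-\lambda y$ for $\|\cdot\|$, and $d^\e\to\cL'$ at dyadic times. The landscape $\cL'$ is independent of $B$, of the lower curves and of the lower landscapes. By Lemma \ref{lem:flow}(ii), it suffices to show that $h=H+\Gamma$, where $\Gamma=\Gamma[H,f,\cL']$. Monotonicity gives
\begin{equation}\label{eq:sandwich}
d^\e(x,s;y,t)\le S^\e_\lambda(y,t)-S^\e_\lambda(x,s).
\end{equation}

\emph{The lower bound.} Fix $\delta,R>0$. We claim that there is a random $\tau_0>0$ such that, for $|x|\le R$ and dyadic $s<t\le s+\tau_0$,
\begin{equation}\label{eq:step}
h(x,s)\ge H(x,s)+\delta\quad\Longrightarrow\quad h(y,t)\ge h(x,s)+\cL'(x,s;y,t)\ \text{ for all }y.
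\end{equation}
By uniform continuity there is $\rho>0$ such that the hypothesis forces $h\ge H+\delta/2$ on $[x-\rho,x+\rho]\times[s,s+\rho]$. Put $v^\e(y,r)=h^\e(x,s)+d^\e(x,s;y,r)$. We show that $v^\e<H^\e$ for $|y-x|\ge\rho$.

By shear invariance, $S_\lambda(y,r)$ has the law of $S_0(y+\lambda r/2,r)+\lambda y+\lambda^2r/4$ as a process. Hence
$$|S_\lambda(y,s)-S_\lambda(x,s)-\lambda(y-x)|\le C_\lambda(1+|x|+|y|+|\lambda|)^{3/4},$$
with identically distributed $C_\lambda$. Almost surely $C_\lambda\vee C_{-\lambda}\le\lambda^{1/8}$ for arbitrarily large $\lambda$. So, given any $A$, there is a $\lambda$ with
$$S_{\mp\lambda}(y,s)-S_{\mp\lambda}(x,s)\le-A(1+|y|)\quad\text{for } |x|\le R,\ \pm(y-x)\ge\rho,\ s\le T.$$
Take $A=(1+R)\|h\|+\|H\|+3$. Then choose $\tau_0\le\rho$ so that $|S_{\pm\lambda}(y,r)-S_{\pm\lambda}(y,s)|\le1+|y|$ whenever $|r-s|\le\tau_0$. By \eqref{eq:sandwich}, for small $\e$ we have $v^\e(y,r)<H^\e(y,r)$ when $|y-x|\ge\rho$ and $s\le r\le t$.

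So during $[s,t]$, every site has $h^\e>H^\e$ or $v^\e<H^\e$. At a site where $v^\e=h^\e$ the second option is impossible, so both curves use $\Pi^l$ there. The initial order $v^\e\le h^\e$ is therefore preserved, and \eqref{eq:step} follows.

A chain to $q$ with $b_J\ge0$ satisfies $f(x_0)+\cL'(q_0;q_j)+\cL'(q_j;q)\ge H(q)$. By Lemma \ref{lem:facts}(i), such chains stay in a compact set that does not depend on $n$. For large $n$, induction with \eqref{eq:step} gives $h(q_j)-H(q_j)\ge b_j$ along every chain whose budgets are at least $\delta$. Thus $h\ge H+\Gamma$.

\emph{The upper bound for $p=0$.} Fix $s$. Let $v^\e$ be the $\Pi^l$-solution started at time $s$ from the maximum of the wedges with tips $(x,h^\e(x,s))$, over the sites where $h^\e>H^\e$. We claim that $h^\e\le H^\e\vee v^\e$ at all later times. Suppose $H^\e\vee v^\e$ drops at a site where it equals $h^\e$. It has a local maximum there, and hence so does $h^\e$. If $h^\e=H^\e$ at that site, the ring came from the clock of $H^\e$. Otherwise it came from $\Pi^l$. In both cases $h^\e$ uses that clock and drops as well.

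So whenever $h^\e(y,t)>H^\e(y,t)$, there is an $x$ with
$$h^\e(x,s)>H^\e(x,s),\qquad h^\e(y,t)\le h^\e(x,s)+d^\e(x,s;y,t).$$
These $x$ stay bounded as $\e\to0$, by \eqref{eq:sandwich} with $\lambda=\pm1$. Iterate and let $\e\to0$. If $h(q)>H(q)$, we obtain for every large $n$ an $n$-chain with nonnegative budgets and $b_J\ge h(q)-H(q)$.

Apply this to the upper curve $h^\delta$ started from $f-\delta$, with $\delta$ small. The resulting chains have budgets at least $\delta$ for $f$. So $h^\delta\le H+\Gamma$, and
$$\E[H(q)+\Gamma(q)]\ge\E h^\delta(q)=\E h(q)-\delta.$$

\emph{Conclusion.} The law of $(B,H,\cL')$ and the mean of $h(q)$ are the same for all $p$ and all subsequences. So $\E[H(q)+\Gamma(q)]\ge\E h(q)$ in every case. Together with the lower bound, this gives $h=H+\Gamma$.
\end{proof}

\begin{corollary}\label{cor:ordered}
Let $f_1\le\dots\le f_k$ belong to $\cU$. The law of $(\cK_{s,t}f_l)_{l\le k}$ is the same for all limit flows.
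\end{corollary}

\begin{proof}
Take $s=0$; the proof above applies to any starting time. Outside a null set of $B$, the claim holds for $f_l=\phi_l+B$, for all ordered $\phi_l$ with rational breakpoints and values. Fix such a $B$. For ordered $g_l\in\mathrm{NW}$, put
$$\phi_{l,n}(x)=\frac ln+\max\Big(-n,\ \max_{z}\big\{n^{-1}\lceil n(g_l(z)-B(z))\rceil-n|x-z|\big\}\Big),$$
where $z$ runs over the points at which $g_l$ is finite. Lemma \ref{lem:flow}(iii) applies to $\phi_{l,n}+B$ and $g_l$, so the claim holds on $\mathrm{NW}$. Every ordered family in $\cU$ is an increasing limit of ordered families in $\mathrm{NW}$.
\end{proof}

\section{The Busemann difference profile}

In this section $\cK$ is a limit flow for $p=0$. We show that a maximizer is unlikely to lie near a point where two solutions cross. The first lemma locates the crossing with an ordinary landscape.

\begin{lemma}\label{lem:basin}
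For continuous $f,g\in\cU$, we can couple $\cK_{0,r}$ with a landscape so that
$$\cK_{0,r}f=f\cL_{0,r}\ge\cK_{0,r}g\quad\text{on }\{f\cL_{0,r}>g\cL_{0,r}\},$$
and likewise with $f$ and $g$ exchanged.
\end{lemma}

\begin{proof}
Let $X,X',F$ be the free solutions from $f^\e,g^\e$ and $f^\e\vee g^\e$, so that $X,X'\le F$. At each site $x$, let $\Pi_x$ be the clock that $F$ is currently using. The $\Pi_x$ are independent Poisson processes. Let $\hat f,\hat g$ be the solutions from $f^\e,g^\e$ in the basic coupling they define. Then $F=\hat f\vee\hat g$.

We claim that $X=F$ wherever $\hat f=F$. This holds initially, and only rings of $\Pi$ can affect it. Work in lattice units, and suppose $\hat f(x)=F(x)$ just after $\Pi_x$ rings. Then $\hat f(x')=F(x)+1$ at a neighbour $x'$. This forces $\hat f(x')=F(x')$, so $X(x')=F(x)+1$, and hence $X(x)=F(x)$. The same argument applies to $X'$ and $\hat g$. Now let $\e\to0$ and use Theorem \ref{thm:ACH}.
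\end{proof}

We take Busemann functions as initial data. Let $B_1,\dots,B_k$ be independent Brownian motions, where $B_i$ has drift $2i$. Define $W_j=V_j-V_j(0)$, where
\begin{equation}\label{eq:SH}
V_j(x)=B_1(x)+\sup_{y_j\le\dots\le y_2\le x}\ \sum_{i=2}^j(B_i-B_{i-1})(y_i).
\end{equation}
This is the stationary horizon of \cite{Busani}. We quote its properties from \cite{BSS}.

\begin{lemma}\label{lem:SH}
Each $W_i$ is a Brownian motion with drift $2i$. For an independent landscape, the increments of $(W_i\cL_{0,r})_{i\le k}$ have the same joint law as those of $(W_i)_{i\le k}$. For $i<j$, the increments of $(W_i,W_j)$ have the law of the increments of
$$\Big(\beta(x),\ \beta(x)+\sup_{y\le x}(\beta'-\beta)(y)\Big),$$
where $\beta,\beta'$ are independent Brownian motions with drifts $2i,2j$. The reflected pair $(W_j(-x),W_i(-x))$ has the same description, with drifts $-2j,-2i$.
\end{lemma}

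Let $c_1,\dots,c_k$ be standard normal variables, independent of each other and of $W$. Put
\begin{equation}\label{eq:data}
f_i=W_i+c_i,\qquad X_i=\cK_{0,r}f_i.
\end{equation}
The increments of $X_i$ are Brownian with drift $2i$. For $i<j$, apply Lemma \ref{lem:basin} to $f_i,f_j$, conditionally on the data. This gives a landscape $\cL$ independent of $(W,c)$. The difference profile
$$\Delta=f_j\cL_{0,r}-f_i\cL_{0,r}$$
is nondecreasing and tends to $\pm\infty$ at $\pm\infty$. It has only countably many plateaus, and $c_j-c_i$ has a density. So it has a single zero, which we call $z_{ij}=z_{ji}$. We have
\begin{equation}\label{eq:cross}
X_i=f_i\cL_{0,r}\ge X_j\ \text{ left of }z_{ij},\qquad X_j=f_j\cL_{0,r}\ge X_i\ \text{ right of }z_{ij}.
\end{equation}

Fix $n$ with $\alpha_n\ge12$ in Lemma \ref{lem:facts}(iv), and let $\nu=1/n$ and $\eta=\nu/30$. For small $\tau$ put
$$m=\tau^{1/3-\eta},\qquad w=\tau^{2/3-\eta},\qquad R=(\log1/\tau)^{2/5}.$$
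An event is \textbf{overwhelming} if its complement has probability $O(\tau^q)$ for every $q$. Fix $y\in\R$ and $0<r_0<T$. Let $\cA(x)=\cL''(x,0;y,t')$, where $\cL''$ is a landscape independent of everything else. All bounds below are uniform in $r\in[0,T]$ and $t'\in[r_0,T]$.

\begin{proposition}\label{prop:crossing}
For $i\ne j$ and small $\tau$,
$$\P\Big(|z_{ij}|\le R,\ \ X_i+\cA\le(X_i+\cA)(z_{ij})+4m\ \text{ on }[z_{ij}-2,z_{ij}+2]\Big)\le\tau^{2/3+4\eta}.$$
\end{proposition}

\begin{proof}
By reflection we may assume $i<j$. Represent the increments of $(f_i\cL_{0,r},f_j\cL_{0,r})$ by $\beta,\beta'$ as in Lemma \ref{lem:SH}, using extra randomness independent of everything else. With overwhelming probability, each of $\beta,\beta',X_i,\cA$ and $f_j\cL_{0,r}$ oscillates by at most $m$ on every interval of length $2w$ in $[-R-3,R+3]$. Assume this, together with the event in the statement. Let $u\in w\Z$ satisfy $u\le z_{ij}<u+w$. Then:
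\begin{itemize}
\item[(a)] $|\Delta(u)|\le2m$;
\item[(b)] $\beta'-\beta\le(\beta'-\beta)(u)+2m$ on $[u-1,u]$;
\item[(c)] $\beta+\cA\le(\beta+\cA)(u)+6m$ on $[u-1,u]$;
\item[(d)] $X_i+\cA\le(X_i+\cA)(u)+6m$ on $[u,u+1]$.
\end{itemize}
Here (b) holds because $\Delta$ increases on $[u,u+w]$, so that $\beta'-\beta$ meets its running maximum there. For (c) we used \eqref{eq:cross}.

Fix $u$, and first replace the increments of $\cA$ on $[u-1,u+1]$ by those of an independent Brownian motion. Conditions (b) and (c) say that, to the left of $u$, the three independent motions $\beta',\beta,-\cA$ stay in order up to an error $6m$. By Lemma \ref{lem:facts}(iii) this has probability at most $m^{3-o(1)}$; the bounded drifts are removed by the Cameron--Martin formula and H\"older's inequality. These two conditions do not involve $c_j-c_i$, so (a) contributes a further factor $Cm$.

Let $\pi$ be the probability of (d) given everything except the increments of $\cA$ to the right of $u$. It is a function of the increments of $X_i$. Its $n$th moment is the probability that $n$ independent Brownian motions stay below the increments of $-X_i$, up to an error $6m$. By Lemma \ref{lem:facts}(iv) and the Cauchy--Schwarz inequality, $\E\pi^n\le Cm^6$. So $\P(\pi>m^\nu)\le Cm^5$. The four conditions together thus have probability at most
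$$m^\nu\,m^{4-o(1)}+Cm^5\le m^{4+\nu-o(1)}.$$

By Lemma \ref{lem:facts}(ii), scaling and the Cameron--Martin formula, the true increments of $\cA$ on $[u-1,u+1]$ have a density whose $L^q$ norm is at most $C_qe^{C_qR^2}=\tau^{-o(1)}$, for each $q$. So H\"older's inequality preserves the last bound. Summing over the $O(R/w)$ values of $u$ gives $\tau^{2/3+\nu/3-5\eta-o(1)}$, and $\nu/3=10\eta$.
\end{proof}

\section{Ordered solutions as coordinates}

Keep the notation of the last section. Let $\cK'$ be an independent limit flow, for any $p$, and let $r$ and $\tau$ be rational.

\begin{proposition}\label{prop:exchange}
Given $X_1,\dots,X_k$, the families $Y_i=\cK_{r,r+\tau}X_i$ and $Y_i'=\cK'_{r,r+\tau}X_i$ can be coupled so that, for each $i$,
$$\E\big[\sup(Y_i\vee Y_i'+\cA)-\sup(Y_i\wedge Y_i'+\cA)\big]\le C\tau^{1+3\eta}.$$
\end{proposition}

\begin{proof}
Sort the values $X_1(x),\dots,X_k(x)$ at each $x$, to get continuous functions $U_1\le\dots\le U_k$. By Corollary \ref{cor:ordered}, we can couple the two flows on $[r,r+\tau]$, given $X$, so that
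\begin{equation}\label{eq:sorted}
\cK_{r,r+\tau}U_l=\cK'_{r,r+\tau}U_l\quad\text{for all }l.
\end{equation}
We drop the time indices. By \eqref{eq:cross}, on an interval that contains no $z_{ij}$, $j\ne i$, the curve $X_i$ coincides with a single $U_l$. So $X_i$ switches between the coordinates $U_l$ at most $k-1$ times. We show that $Y_i$ and $Y_i'$ agree away from the switches.

Call $f$ regular if $|f(x)-f(x')|\le\frac m4(1+|x-x'|/w)$ for all $x\in\R$ and $|x'|\le R+1$. With overwhelming probability all $X_i$ are regular, and then so are all $U_l$. Note that $\tau^{1/3}\ll m\ll w^2/\tau$. So for regular $f$, Lemma \ref{lem:facts}(i) shows that with overwhelming probability, for all $|x'|\le R+1$,
\begin{equation}\label{eq:local}
|f\cL_{0,\tau}(x')-f(x')|\le m,\qquad \sup_{|x-x'|\ge w}\{f(x)+\cL(x,0;x',\tau)\}<f(x')-m.
\end{equation}

Let $J=[aw,(a+1)w]$, $a\in\Z$, meet $[-R,R]$. Let $I$ be the open interval with the same centre and three times the length. Write $f|_I$ for the function equal to $f$ on $I$ and to $-\infty$ elsewhere. By Lemma \ref{lem:flow}(iv), $\cK f=\cK(f|_I)\vee\cK(f|_{I^c})$. By \eqref{eq:local} and Lemma \ref{lem:flow}(i), $\cK(f|_{I^c})<f-m\le\cK f$ on $J$ with overwhelming probability. Hence, with overwhelming probability,
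$$\cK f=\cK(f|_I)\quad\text{on }J.$$
The pair $f|_I\le f$ is ordered, so by Corollary \ref{cor:ordered} the same statement holds for $\cK'$.

Apply this to every $J$, with $f=X_i$ and $f=U_l$, and use \eqref{eq:sorted}. With overwhelming probability:
\begin{itemize}
\item $|Y_i-X_i|\le m$ and $|Y_i'-X_i|\le m$ on $[-R,R]$;
\item $Y_i=Y_i'$ at each point of $[-R,R]$ farther than $2w$ from all $z_{ij}$, $j\neq i$.
\end{itemize}

Let $x^*$ maximize $Y_i\vee Y_i'+\cA$. It maximizes $Y_i+\cA$ or $Y_i'+\cA$. Both $Y_i$ and $Y'_i$ have Brownian increments with drift $2i$, so Lemma \ref{lem:facts}(i) gives
$$\P(|x^*|>R-3)\le Ce^{-cR^3/\log^3R}.$$
Thus $|x^*|\le R-3$ is overwhelming. So is the event that $X_i$ and $\cA$ oscillate by at most $m$ on intervals of length $2w$ in $[-R,R]$.

On these events, the difference of suprema in the statement is at most $2m$. It vanishes unless $|x^*-z_{ij}|\le2w$ for some $j$. In that case
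$$X_i+\cA\le(X_i+\cA)(x^*)+2m\le(X_i+\cA)(z_{ij})+4m\quad\text{on }[-R,R].$$
By Proposition \ref{prop:crossing}, these events contribute at most $2km\,\tau^{2/3+4\eta}=2k\,\tau^{1+3\eta}$. The difference of suprema has bounded second moment, so the complementary event contributes $O(\tau^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $\cK$ be a limit flow for $p=0$, and let $\cK'$ be an independent limit flow for any $p$. We show that they have the same law. The starting time plays no role, so we begin with the interval $[0,T]$.

\emph{Busemann data.} Let $\mathbf f=(f_1,\dots,f_k)$ be as in \eqref{eq:data}. Let $\Phi$ be a bounded Lipschitz function of the values of $k$ curves at finitely many points. For rational $r$, put
$$\Theta(r)=\E\big[\Phi(\cK'_{r,T}\,\cK_{0,r}\mathbf f)\mid\mathbf f\big],$$
where an operator over an empty time interval is the identity.

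Suppose $r+\tau\le T-r_0$. Then $\Theta(r+\tau)$ and $\Theta(r)$ are obtained by applying $\cK'_{r+\tau,T}$ to the families $Y$ and $Y'$ of Proposition \ref{prop:exchange}. By monotonicity,
$$|\cK'_{r+\tau,T}Y_i-\cK'_{r+\tau,T}Y_i'|\le\cK'_{r+\tau,T}(Y_i\vee Y_i')-\cK'_{r+\tau,T}(Y_i\wedge Y_i').$$
The mean of the right side at $y$ involves only the laws of single solutions. By Lemma \ref{lem:flow}(i), it is the quantity bounded in Proposition \ref{prop:exchange}, with $t'=T-r-\tau$. Therefore
$$\E|\Theta(r+\tau)-\Theta(r)|\le C\tau^{1+3\eta}.$$
Sum over a partition of $[0,T-r_0]$ and let $\tau\to0$. This gives $\Theta(0)=\Theta(T-r_0)$ almost surely.

Over the remaining time $r_0$, either flow changes a Brownian profile at a given point by $O(r_0^{1/3})$ in mean. Letting $r_0\to0$ yields $\Theta(0)=\Theta(T)$. Now let $\Phi$ run over a countable determining class. We find that $\cK_{0,T}\mathbf f$ and $\cK'_{0,T}\mathbf f$ have the same law for almost every $\mathbf f$.

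\emph{Cones.} Let $\psi_i(x)=a_i-\lambda|x-x_i|$, with $\lambda>0$ and $x_1\le\dots\le x_k$. The differences $\psi_i-\psi_{i-1}$ are nondecreasing. For a large integer $N$, consider the event that for all $i$:
\begin{itemize}
\item $|c_i-\psi_i(0)|\le1/N$, and $|B_i-\psi_i+\psi_i(0)|\le1/N$ on $[-N,N]$;
\item $|B_i(x)-B_i(\pm N)-2i(x\mp N)|\le1/N+|x\mp N|/2$ for $\pm x\ge N$.
\end{itemize}
This event has positive probability. On it,
$$(B_i-B_{i-1})(x')\le(B_i-B_{i-1})(x)+C/N\quad\text{whenever } x'\le x,\ |x|\le N.$$
So \eqref{eq:SH} gives $|f_i-\psi_i|\le C/N$ on $[-N,N]$, and $f_i\le C(1+|x|)$ everywhere, with $C$ independent of $N$. For each $N$ we may choose such an $\mathbf f$ for which the two laws agree. By Lemma \ref{lem:flow}(iii), they agree for $(\psi_i)_{i\le k}$. Letting $\lambda\to\infty$, they agree for any finite family of single-point data $\omega_1,\dots,\omega_k\in\mathrm{NW}$.

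\emph{General data.} If $g=\max_i\omega_i$, then
$$\cK'_{0,T}g\ \ge\ \max_i\cK'_{0,T}\omega_i\ \overset d=\ \max_i\cK_{0,T}\omega_i\ =\ \cK_{0,T}g\ \overset d=\ \cK'_{0,T}g.$$
By \eqref{eq:squeeze}, the first inequality is an equality. So the two laws agree on finite families in $\mathrm{NW}$ and, by increasing limits, on finite families in $\cU$. Independent increments and Lemma \ref{lem:flow}(i) extend this to families with different starting and ending times.

All limit flows therefore have the same law. Lemma \ref{lem:flow}(ii) now gives the convergence, and the rest of that lemma gives part 1. Part 2 follows because the limit is unique: these symmetries only change the approximating data or the value of $\e$.

For part 3, apply Proposition \ref{prop:ordered} with $\phi_1=0$, $\phi_2=c$ and $T=t$. We have $h_2(y,t)\le h_1(y,t)\vee(c+B\cL^2_{0,t}(y))$. Also $h_1(y,t)\ge B(y)+\cL^1(y,0;y,t)$, and the last term is unbounded above and independent of $(B,\cL^2)$. So $h_2(y,t)=h_1(y,t)$ with positive probability.

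Finally, take a geodesic of $\cL^2$ that realizes $B\cL^2_{0,t}(y)$. Once $c$ exceeds a finite random threshold, every chain along this geodesic has all its budgets at least $1$. Then $h_2(y,t)=c+B\cL^2_{0,t}(y)$, as required.
\end{proof}

\end{document}
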